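\documentclass[12pt,oneside]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\SpOne}{\operatorname{Sp}(1)}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Was}{\operatorname{Was}}
\newcommand{\nn}{\mathbf n}

\title[Spectral gaps for compact simple Lie groups]
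{Improved spectral gaps for all random walks on compact simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound from below the spectral gap of an arbitrary random walk on a compact
connected simple Lie group $G$.  There are $A<1$ and $r_0$, depending only on
$G$, such that every probability measure $\mu$ on $G$ satisfies
\[
  \gap_r(\mu)\ge \tfrac12\,\gap_{r_0}(\mu)\,(\log r)^{-A}
  \qquad (r\ge r_0).
\]
For $\SU(2)$ and $\SO(3)$ one may take $A=0.7894$.  Varj\'u's exponent is $2$
for these two groups and exceeds $1$ for every simple group.
It follows that every universal gate set in $\SU(d)$ reaches precision
$\varepsilon$, without inverses, using $o(\log^2(1/\varepsilon))$ gates.  For
a qubit $O(\log^{1.7894}(1/\varepsilon))$ gates suffice, which settles a
problem of Bouland, Shyaka and Zhang.
\end{abstract}

\maketitle

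\section{Introduction}
Let $G$ be a compact connected Lie group whose Lie algebra $\g$ is simple.
For an irreducible unitary representation $\pi$, let $|\pi|^2$ be its Casimir
eigenvalue, so that $|\pi|$ is comparable to the norm of the highest weight.
The spectral gap of a Borel probability measure $\mu$ up to frequency $r$ is
\[
  \gap_r(\mu)=1-\max_{0<|\pi|\le r}\|\pi(\mu)\|,
  \qquad \pi(\mu)=\int_G\pi(g)\,d\mu(g).
\]
Suppose that $\mu$ is uniform on a finite set which contains $1$ and generates
a dense subgroup.  The spectral gap conjecture predicts that $\gap_r(\mu)$
stays bounded away from zero; see \cite{GJS1999,BenoistSaxce2016}.  For
generators with algebraic entries this is a theorem of Bourgain--Gamburd
\cite{BG2008,BG2012} and Benoist--de~Saxc\'e \cite{BenoistSaxce2016}.
For arbitrary measures, the best bound known to us is due to Varj\'u
\cite[Theorem~6]{Varju2013}, following Dolgopyat \cite{Dolgopyat2002}.  It has
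the form $\gap_r(\mu)\gg\gap_{r_0}(\mu)(\log r)^{-A}$, where $A=1+2/d$ for
$\SU(d)$ and $1<A\le2$ in general.

Short words which are very close to the identity have recently led to better
diameter bounds for symmetric generating sets
\cite{Elkasapy2016,Kuperberg2023,Yehuda2026}.  Passing from a diameter to a gap
doubles the exponent \cite[Lemma~5]{Varju2013}, so even the qubit exponent
$1.137\ldots$ of \cite{Yehuda2026} gives only $A=2.27\ldots$.  We adapt
Yehuda's doubling construction so that it acts on the random walk itself, and
obtain $A<1$ for every $G$.

\subsection{Main result}

Put $m=\dim G$.  Let $x_1=2.170086\ldots$ be the largest root of
$x^3=x^2+3x-1$, and define
\[
  \lambda_G=\begin{cases}x_1,& m=3,\\ (2^m+1)^{1/m},& m>3,\end{cases}
  \qquad\qquad
  A_G=\frac{\log4}{\log\lambda_G}-1 .
\]
Since $\lambda_G>2$, we have $A_G<1$.  For $\SU(2)$ and $\SO(3)$,
$A_G=0.78930\ldots$.

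\begin{theorem}\label{thm:global}
For every $A>A_G$ there is $r_0=r_0(G,A)$ such that, for every Borel
probability measure $\mu$ on $G$ and every $r\ge r_0$,
\[
  \gap_r(\mu)\ge\tfrac12\,\gap_{r_0}(\mu)\,(\log r)^{-A}.
\]
\end{theorem}

Section~\ref{sec:applications} derives two consequences: a faster rate of
equidistribution for all random walks on $G$, and a bound with exponent below
$2$ for approximation by words without inverses.
The spectral gap conjecture itself corresponds to $A=0$, and we do not prove
it.

\subsection{Outline of the construction}

We first construct words, and then evaluate them on the random walk.
Starting from $V_0(x)=x$, introduce two new letters $y_j,z_j$ at each stage
and set
\begin{equation}\label{eq:words}
  V_{j+1}(x)=V_j(x)^{-1}\,V_j(y_j)\,V_j(z_j)^{-1}\,V_j(x),
  \qquad
  W_j=V_j(x)V_j(x')^{-1}.
\end{equation}
Here $V_j(y)$ is obtained from $V_j(x)$ by replacing $x$ with $y$.  The
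letters $y_i,z_i$ with $i<j$, which we call the \emph{parameters} of $V_j$,
are the same in all four factors.

In \cite{Yehuda2026}, a word is repeatedly multiplied by a symmetric copy of
itself, so that its largest components cancel.  Each stage of
\eqref{eq:words} consists of two such doublings.  Our copy is produced by
inverting the word and drawing one letter afresh.  This is the duplication
performed by the Cauchy--Schwarz inequality, as in the theory of uniformity
norms \cite{Gowers2001}.  Consequently, a matrix coefficient of size
$e^{-\Delta}$ for the letters forces one of size $e^{-2\cdot4^j\Delta}$ for
$W_j$, even when $\Delta$ is large.  On the other hand, $W_j$ vanishes at the
identity to order about $\lambda_G^j$ or more.

Now suppose that $\pi$ is the first representation in which the asserted bound
fails.  The walk equidistributes well at all coarser scales, and yet it has a
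slowly decaying eigenvector in $\pi$.  Applying one fixed word $W_j$ several
times, we find an element $t$, somewhat farther than $1/|\pi|$ from the
identity, whose random conjugates have a large average matrix coefficient.
This contradicts the decay of characters.

Induction on the scale goes back to the Solovay--Kitaev algorithm and is also
the framework of \cite{Varju2013}.  From Kuperberg \cite{Kuperberg2023} we
take the idea of steering a small element by conjugators of much lower
precision.

\subsection{Geometric viewpoint}
Fix the parameters and let $x$ vary near the identity.  For $j\ge1$, the
values of $V_j(x)$ are all conjugate.  In the unit quaternions, their
imaginary parts therefore lie on a small two-sphere.  For a single conjugate
pair, this constraint gives the normal form of \cite{Yehuda2026}, where three
components are then followed separately.  For a whole family we follow
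instead its diameter, the largest area of a triangle in it, and the largest
volume of a tetrahedron in it.

The next family consists of the conjugates $p^{-1}tp$, where $t$ is a quotient
of two members of the present one.  To first order, it is obtained by taking
cross products with $\operatorname{Im}t$.  This kills one direction of the
family, so the new diameter is only the old area.  The sphere keeps the new
family nearly flat.  If the three quantities have orders $(D,E,F)$, the
outcome is
\[
  (D,E,F)\longmapsto(E,\ D+F,\ 2E+F),
\]
and the growth rate of this map is $x_1$.  In higher dimension we use only the
loss of one direction per stage.  That is already enough to beat the rate $2$
of an ordinary commutator, which would give $A_G=1$.

\section{Reflected words}\label{sec:words}

Fix an $\Ad$-invariant inner product on $\g$.  It defines the Casimir operator
and a bi-invariant distance $d$ on $G$; we write $|g|=d(g,1)$.  Haar
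probability measure is denoted by $dg$.

\begin{lemma}\label{lem:nontrivial}
Each $W_j$ is a non-trivial element of the free group on its $2j+2$ letters.
\end{lemma}

\begin{proof}
We show that, for distinct letters $a_1,\dots,a_s$ which are not parameters of
$V_j$, the elements $V_j(a_i)$ are a free basis of the group they generate.
This is clear for $j=0$.  If the $a_i$ are not parameters of $V_{j+1}$, apply
the statement for $j$ to $a_1,\dots,a_s,y_j,z_j$.  It shows that the elements
$p_i=V_j(a_i)$ and $t=V_j(y_j)V_j(z_j)^{-1}$ form a free basis.  A non-empty
product of factors $p_i^{-1}t^{e}p_i$, with $e\ne0$ and with consecutive
indices distinct, is reduced in this basis.  Hence the elements
$V_{j+1}(a_i)=p_i^{-1}tp_i$ form a free basis as well.
\end{proof}

The following inequality is the reason for the shape of \eqref{eq:words}.

\begin{lemma}\label{lem:reflection}
Let $\pi$ be a finite-dimensional unitary representation of $G$, and let $f$
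be a unit vector.  Evaluate the letters of $W_j$ at independent random
elements with a common law $\rho$.  Then $M=\E\,\pi(W_j)$ is positive
semidefinite, and
\[
  \langle Mf,f\rangle\ge|\langle\pi(\rho)f,f\rangle|^{2\cdot4^j}.
\]
\end{lemma}

\begin{proof}
Let $\Psi_i=\E_x\,\pi(V_i(x))$, a function of the parameters of $V_i$.
Averaging over $y_i$ and $z_i$ gives
\[
  \E_{y_i,z_i}\langle\Psi_{i+1}f,f\rangle
  =\E_x\bigl\|\Psi_i^*\,\pi(V_i(x))f\bigr\|^2
  \ge\|\Psi_i^*\Psi_if\|^2
  \ge\|\Psi_if\|^4
  \ge|\langle\Psi_if,f\rangle|^4 .
\]
By Jensen's inequality, the numbers $a_i=\E|\langle\Psi_if,f\rangle|$ satisfy
$a_{i+1}\ge a_i^4$.  Also $a_0=|\langle\pi(\rho)f,f\rangle|$.  Finally,
$M=\E\,\Psi_j\Psi_j^*$ is positive semidefinite and
$\langle Mf,f\rangle=\E\|\Psi_j^*f\|^2\ge a_j^2$.
\end{proof}

\section{Conjugate families}\label{sec:families}

In this section we work in the group $\SpOne\subset\R^4$ of unit quaternions.

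\begin{definition}
For a non-empty set $S\subset\SpOne$ and $i=1,2,3$, put
\[
  \omega_i(S)=\sup_{p_0,\dots,p_i\in S}|p_0\wedge\dots\wedge p_i|,
\]
using the Euclidean norm on $\bigwedge^{i+1}\R^4$.
\end{definition}

These numbers are at most $1$, and they do not change when $S$ is multiplied
on either side by a unit quaternion.  They can be bounded from above by
\begin{equation}\label{eq:differences}
  |p_0\wedge\dots\wedge p_i|\le|(p_1-p_0)\wedge\dots\wedge(p_i-p_0)|.
\end{equation}
If $1\in S$ and $v,v',v''$ are imaginary parts of elements of $S$, then the
choice $p_0=1$ gives
\begin{equation}\label{eq:imaginary}
  |v|\le\omega_1(S),\qquad
  |v\times v'|\le\omega_2(S),\qquad
  |\det(v,v',v'')|\le\omega_3(S).
\end{equation}

\begin{lemma}\label{lem:family}
Let $q,r\in S$, let $t=qr^{-1}$, and let $S'=\{p^{-1}tp:p\in S\}$.  Write
$\omega_i=\omega_i(S)$ and $h=\omega_3+\omega_1^2\omega_2$.  Then, with
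absolute implied constants,
\[
  \omega_1(S')\ll\omega_2,\qquad
  \omega_2(S')\ll\omega_1h,\qquad
  \omega_3(S')\ll\omega_2^2h .
\]
\end{lemma}

\begin{proof}
Replacing $S$ by $Sr^{-1}$ leaves $t$ unchanged and conjugates $S'$.  We may
thus assume that $1,t\in S$.  Let $T=\operatorname{Im}t$.  If $T=0$, then $S'$
is a point, so assume $T\ne0$.  For $p=a+v\in S$, with $a$ real and $v$
imaginary, the rotation formula gives
\[
  p^{-1}tp=t+Z,\qquad Z=-2a\nn+2v\times\nn,\qquad \nn=v\times T.
\]
By \eqref{eq:imaginary},
\[
  |T|\le\omega_1,\qquad|\nn|\le\omega_2,\qquad|\nn|\le\omega_1|T|.
\]
In particular $|Z|=2|\nn|\le2\omega_2$.

Use primes for the vectors attached to other elements of $S$.  Since
$\nn\times\nn'=\det(v,v',T)\,T$, expanding the cross product gives
\[
  |Z\times Z'|
  \le4|\nn\times\nn'|+12\,\omega_1|\nn||\nn'|
  \le4|T|\omega_3+12|T|\omega_1^2\omega_2
  \le12|T|h .
\]
Next, $Z\cdot T=-2|\nn|^2$.  The identity
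\[
  \det(Z,Z',Z'')\,T
  =(Z\cdot T)\,Z'\times Z''+(Z'\cdot T)\,Z''\times Z+(Z''\cdot T)\,Z\times Z'
\]
therefore yields $|\det(Z,Z',Z'')|\le72\,\omega_2^2h$.  Differences of
elements of $S'$ are differences of the vectors $Z$, so the lemma follows from
\eqref{eq:differences} and multilinearity.
\end{proof}

\section{The recursion}\label{sec:recursion}

Let $k_j$ be the order of vanishing at the origin of the analytic map
\[
  (X_1,\dots,X_{2j+2})\longmapsto\log W_j(\exp X_1,\dots,\exp X_{2j+2}),
  \qquad X_i\in\g.
\]
Thus $k_j\ge k$ if and only if $|W_j|\ll_j\varepsilon^k$ whenever all letters
are within $\varepsilon$ of the identity.  The number $k_j$ depends only on
$j$ and $\g$.

\begin{theorem}\label{thm:local}
Every $k_j$ is finite, and $k_j\gg\lambda_G^{\,j}$ for all $j$ divisible by
$m$.
\end{theorem}

We treat the three-dimensional case first.  Define
\[
  (D_0,E_0,F_0)=(1,2,3),\qquad
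  (D_{j+1},E_{j+1},F_{j+1})=(E_j,\ D_j+F_j,\ 2E_j+F_j).
\]
The sequence $D_j$ begins $1,2,4,9,19,42,90$.

\begin{proposition}\label{prop:three}
If $m=3$, then $k_j\ge D_j$ for every $j$.
\end{proposition}

\begin{proof}
We may take $G=\SpOne$.  Fix all parameters within $\varepsilon$ of the
identity, and let $S_j=\{V_j(x):|x|\le\varepsilon\}$.  Then $S_{j+1}$ arises
from $S_j$ as in Lemma~\ref{lem:family}, with $q=V_j(y_j)$ and $r=V_j(z_j)$.
We claim that
\[
  \omega_1(S_j)\ll_j\varepsilon^{D_j},\qquad
  \omega_2(S_j)\ll_j\varepsilon^{E_j},\qquad
  \omega_3(S_j)\ll_j\varepsilon^{F_j}.
\]
For $j=0$ this is \eqref{eq:differences}.  The inequality $F_j\le2D_j+E_j$
holds for $j=0$, and also afterwards, because
$2D_{j+1}+E_{j+1}-F_{j+1}=D_j$.  Hence the claim for $j$ gives
$h\ll_j\varepsilon^{F_j}$, and Lemma~\ref{lem:family} gives the claim for
$j+1$.  Finally, $W_j$ is close to $1$ for small $\varepsilon$, and
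$|\operatorname{Im}W_j|=|V_j(x)\wedge V_j(x')|\le\omega_1(S_j)$.
\end{proof}

\begin{proposition}\label{prop:general}
For every $G$, we have $k_m\ge2^m+1$ and $k_{j+m}\ge k_jk_m$.
\end{proposition}

\begin{proof}
Fix $Y_i,Z_i\in\g$ and put $y_i=\exp(\varepsilon Y_i)$,
$z_i=\exp(\varepsilon Z_i)$.  We construct linear maps $\Phi_j:\g\to\g$ such
that, for all $X,X'\in\g$,
\[
  V_j(e^{\varepsilon X})\,V_j(e^{\varepsilon X'})^{-1}
  =\exp\bigl(\varepsilon^{2^j}\Phi_j(X-X')+O(\varepsilon^{2^j+1})\bigr).
\]
Take $\Phi_0$ to be the identity.  With $p=V_j(x)$, $\xi=V_j(x)V_j(x')^{-1}$
and $t=V_j(y_j)V_j(z_j)^{-1}$, we have
\[
  V_{j+1}(x)V_{j+1}(x')^{-1}=p^{-1}\,(t\xi t^{-1}\xi^{-1})\,p .
\]
Since $|p|=O(\varepsilon)$, we can take
\[
  \Phi_{j+1}=\ad(T_j)\circ\Phi_j,\qquad T_j=\Phi_j(Y_j-Z_j).
\]
If $T_j=0$, then $\Phi_{j+1}=0$.  Otherwise $\ad(T_j)$ kills the nonzero
vector $T_j$ in the image of $\Phi_j$, and the rank drops.  Hence $\Phi_m=0$,
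which proves $k_m\ge2^m+1$.

By \eqref{eq:words}, the word $W_{j+m}$ is obtained from $W_m$ by substituting
the elements
\[
  V_j(x),\quad V_j(x'),\quad V_j(y_{j+i}),\quad V_j(z_{j+i})
  \qquad(0\le i<m)
\]
for $x,x',y_i,z_i$.  Multiplying all arguments of $V_1$ on the right by one
element conjugates its value, and so the same is true of $W_m$.  After
multiplication by $V_j(x)^{-1}$, each of the displayed elements is a value of
$W_j$.  If all letters are within $\varepsilon$ of the identity, it follows
that $|W_{j+m}|\ll_j(\varepsilon^{k_j})^{k_m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The group $G$ contains a copy of $\SU(2)$ or $\SO(3)$, hence free groups of
every finite rank.  By Lemma~\ref{lem:nontrivial}, the word map $W_j$ is not
constant on the connected analytic manifold $G^{2j+2}$.  Therefore
$k_j<\infty$.

For $m>3$, the lower bound follows from Proposition~\ref{prop:general}.  For
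$m=3$, the recursion for $(D_j,E_j,F_j)$ is given by a primitive non-negative
matrix with characteristic polynomial $x^3-x^2-3x+1$.  Thus $D_j\asymp x_1^j$,
and Proposition~\ref{prop:three} applies.
\end{proof}

\section{Small values and characters}\label{sec:analysis}

For a probability measure $\nu$ on $G$, its Wasserstein distance from Haar
measure is
\[
  \Was(\nu)=\sup\Bigl\{\Bigl|\int\psi\,d\nu-\int\psi\,dg\Bigr|:
  \psi\text{ is $1$-Lipschitz}\Bigr\}.
\]
Borda's smoothing inequality \cite[Theorem~1]{Borda2021}, together with
$\sum_{|\pi|\le r}(\dim\pi)^2\ll r^m$, gives
\begin{equation}\label{eq:smoothing}
  \Was(\nu)\ll_G r^{-1}+r^{m/2}\max_{0<|\pi|\le r}\|\pi(\nu)\|
  \qquad(r\ge1),
\end{equation}
where an empty maximum is zero.  Hence there is $B=B(G)\ge1$ such that, for
$u\ge1$,
\begin{equation}\label{eq:mixing}
  \max_{0<|\pi|\le e^{Bu}}\|\pi(\nu)\|\le e^{-Bu}
  \quad\Longrightarrow\quad
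  \Was(\nu)\le e^{-u}.
\end{equation}

The next two lemmas are standard.  We prove them in the uniform versions that
we need.

\begin{lemma}\label{lem:sublevel}
Let $H$ be a compact connected Lie group, and let $\mathcal P$ be a
finite-dimensional space of continuous functions on $H$, invariant under left
and right translations.  There is $c>0$ such that, for all nonzero
$Q\in\mathcal P$ and all $\delta>0$, the set $\{|Q|<\delta\|Q\|_\infty\}$ has
Haar measure $O_{\mathcal P}(\delta^c)$.
\end{lemma}

\begin{proof}
Consider first a nonzero trigonometric polynomial $p$ of bounded degree.  On
the unit circle, factorization gives
\[
  \frac{|p(z)|}{\|p\|_\infty}\ge\prod_l\frac{|z-z_l|}{1+|z_l|},
\]
with boundedly many factors.  Each factor is less than $\delta$ on a set of
measure $O(\delta)$.  This proves the lemma for the circle.

In general, write $H=T_s\cdots T_1$ with circle subgroups $T_i$.  This is
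possible because the Lie algebras of circle subgroups span that of $H$, and
$H$ is compact and connected.  Put
\[
  Q_i(h)=\max\{|Q(ht_i\cdots t_1)|:t_l\in T_l\},
\]
so that $Q_0=|Q|$ and $Q_s=\|Q\|_\infty$.  Fix $h$ and $i\ge1$, and take
$t_{i-1},\dots,t_1$ from a maximizing tuple.  On $T_i$, the function
$p(t)=Q(htt_{i-1}\cdots t_1)$ is a trigonometric polynomial of bounded degree.
It satisfies $\|p\|_\infty=Q_i(h)=Q_i(ht)$ and $|p(t)|\le Q_{i-1}(ht)$.
Integrating the circle estimate over $h$ shows that
$\{Q_{i-1}<\delta Q_i\}$ has measure $O(\delta^{c'})$ for some $c'>0$.  These
$s$ sets cover $\{|Q|<\delta^s\|Q\|_\infty\}$.
\end{proof}

\begin{lemma}\label{lem:character}
There is $c>0$ such that, for every irreducible $\pi$ and every $t$ in a fixed
neighborhood of $1$ with $|\pi||t|\ge1$,
\[
  \frac{|\chi_\pi(t)|}{\dim\pi}\ll_G(|\pi||t|)^{-c}.
\]
\end{lemma}

\begin{proof}
Write $t=\exp X$ with $|X|=|t|$.  Kirillov's character formula
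\cite[Chapter~5]{Kirillov2004} states that
\[
  J(X)\,\frac{\chi_\pi(\exp X)}{\dim\pi}
  =\int_Ge^{i\langle\zeta,\Ad(g)X\rangle}\,dg .
\]
Here $J$ is continuous and independent of $\pi$, with $J(0)=1$.  The vector
$\zeta$ is the highest weight plus half the sum of the positive roots, so
$|\zeta|\ge|\pi|$.  Write the phase as $\tau Q(g)$, where
$\tau=|\zeta||X|\ge1$.

Since $\g$ is simple, the matrix coefficient $Q$ of $\Ad$ is nonzero and has
mean zero.  By compactness of the unit sphere of $\g$, there is a
left-invariant unit vector field $Y$ such that $R=YQ$ has
$\|R\|_\infty\gg1$.  For $\delta=\tau^{-1/4}$,
\[
  \int e^{i\tau Q}\,dg
  =\int e^{i\tau Q}\frac{\delta^2}{R^2+\delta^2}\,dg
  +\frac1{i\tau}\int Y(e^{i\tau Q})\,\frac{R}{R^2+\delta^2}\,dg .
\]
The first integrand has modulus at most $\delta$ where $|R|\ge\sqrt\delta$.
By Lemma~\ref{lem:sublevel}, the first term is therefore bounded by a constant
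times a positive power of $\delta$.  Integration by parts bounds the second
term by $O(\tau^{-1}\delta^{-2})=O(\tau^{-1/2})$.
\end{proof}

We also need to know that $W_j$ is rarely much smaller than its order of
vanishing predicts.  For $t\in G$ and a probability measure $\nu$, let
$\rho(t,\nu)$ be the law of
\begin{equation}\label{eq:letter}
  \prod_{i=1}^m\bigl(g_{2i-1}^{-1}\,t^{-1}\,g_{2i-1}\bigr)
  \bigl(g_{2i}^{-1}\,t\,g_{2i}\bigr),
\end{equation}
where $g_1,\dots,g_{2m}$ are independent with law $\nu$.

\begin{lemma}\label{lem:size}
Fix $j$ and put $k=k_j$.  There are $C,c>0$ with the following property.  Let
$t\ne1$ be sufficiently close to $1$, and let $w$ be the value of $W_j$ at
independent letters with law $\rho(t,\nu)$.  Then $|w|\le C|t|^k$, and
\[
  \Prob\bigl(|w|\le\delta|t|^k\bigr)
  \le C\Bigl(\delta^c+\frac{\Was(\nu)}{\delta}\Bigr)
  \qquad\text{whenever }|t|\le\delta\le1.
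\]
\end{lemma}

\begin{proof}
Write $t=\exp(|t|U)$ with $|U|=1$.  The logarithm of \eqref{eq:letter} is
$|t|L_U+O(|t|^2)$, where
\[
  L_U(g_1,\dots,g_{2m})
  =\sum_{i=1}^m\bigl(\Ad(g_{2i}^{-1})U-\Ad(g_{2i-1}^{-1})U\bigr).
\]
The image of $L_U$ contains a neighborhood of $0$.  Indeed, the vectors
$[Y,\Ad(h)U]$ span a nonzero ideal, so some $m$ of them, say
$[Y_i,\Ad(h_i)U]$, form a basis of $\g$.  Put $g_{2i-1}^{-1}=h_i$ and
$g_{2i}^{-1}=\exp(s_iY_i)h_i$, and apply the inverse function theorem at
$s=0$.

Let $N=2j+2$, and let $P:\g^N\to\g$ be the degree $k$ term in the Taylor
expansion of $\log W_j$.  It is nonzero by the definition of $k$.  Substituting
$N$ copies of $L_U$, in separate variables, into $P$ gives a map
$P_U:G^{2mN}\to\g$ with
\[
  \log w=|t|^kP_U+O(|t|^{k+1}).
\]
This proves the upper bound for $|w|$.  Moreover, $|w|\le\delta|t|^k$ implies
$|P_U|\le C_0\delta$ for some constant $C_0$.

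Because the image of $L_U$ has interior points, $P_U$ is not identically zero.
By compactness, $\|P_U\|_\infty\gg1$ uniformly in $U$.  The functions
$|P_U|^2$ are polynomials of degree at most $2k$ in the entries of the
matrices $\Ad(g_i^{-1})$.  Lemma~\ref{lem:sublevel} therefore shows that
$\{|P_U|\le2C_0\delta\}$ has Haar measure $O(\delta^c)$.

Choose a function with values in $[0,1]$ and Lipschitz constant $O(1/\delta)$
which equals $1$ where $|P_U|\le C_0\delta$ and vanishes where
$|P_U|\ge2C_0\delta$.  Replacing $\nu$ by Haar measure, one variable at a time,
changes its integral by $O(\Was(\nu)/\delta)$.
\end{proof}

\section{From local estimates to spectral gaps}\label{sec:global}

For a probability measure $\mu$ and a non-trivial irreducible $\pi$, put
\[
  \gamma(\pi)=1-\|\pi(\mu)\|^2,\qquad h(\pi)=\max\{1,\log|\pi|\}.
\]

\begin{proposition}[Induction on the frequency]\label{prop:induction}
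For every $A>A_G$ there is $r_0=r_0(G,A)$ with the following property.  Let
$\mu$ be a probability measure, let $\kappa>0$, and let $|\pi|>r_0$.  If
$\gamma(\pi')h(\pi')^A\ge\kappa$ whenever $0<|\pi'|<|\pi|$, then
$\gamma(\pi)h(\pi)^A\ge\kappa$.
\end{proposition}

\begin{proof}
Put $n=\log|\pi|$ and $\alpha=1+A$.  Assume that $n$ is large and that
$\gamma(\pi)<\kappa n^{-A}$.  All constants below, including the lower bound
required of $n$, depend only on $G$ and $A$.

\smallskip
\emph{The constants.}
Choose $\beta$ with $\log4/\log\lambda_G<\beta<\alpha$, and note that
$\beta>1$.  By Theorem~\ref{thm:local}, we can fix $j$ such that $k=k_j$,
$\ell=2\cdot4^j$ and $\Lambda=k^\beta$ satisfy
\begin{equation}\label{eq:Lambda}
  \Lambda\ge4m\ell,\qquad\Lambda\ge k+1.
\end{equation}
Let $c\in(0,1]$ be admissible in both Lemma~\ref{lem:character} and
Lemma~\ref{lem:size}, and put $b=\Lambda/c$.  With $B$ as in
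\eqref{eq:mixing}, choose $\eta>0$, and then an integer $I\ge1$, such that
\begin{equation}\label{eq:eta}
  4bB\eta<1,\qquad
  (4bB)^\alpha\eta^A\le\tfrac18,\qquad
  \bigl(2(m+1)B\,k^{-I}\bigr)^\alpha\le\tfrac14\eta\Lambda^{-I}.
\end{equation}
The last condition can be met because $\alpha>\beta$.  For $0\le i\le I$, set
\[
  \Delta_i=\eta n\Lambda^{i-I},\qquad
  u_i=4b\Delta_i,\qquad
  R_i=(n-2b\Delta_I)\,k^{i-I}.
\]
All of these numbers tend to infinity with $n$.  Since $4b\eta<1$ and
$\Lambda>k$, we have
\begin{equation}\label{eq:room}
  2b\Delta_i\le R_i .
\end{equation}

\smallskip
\emph{The walk at coarser scales.}
Let $\check\mu$ be the image of $\mu$ under inversion.  For $s>0$, consider
the probability measure
\[
  \mu_s=e^{-s}\sum_{l\ge0}\frac{s^l}{l!}\,(\check\mu*\mu)^{*l}.
\]
Then $\|\pi'(\mu_s)\|=e^{-s\gamma(\pi')}$ for each non-trivial irreducible
$\pi'$.  Let $f$ be a unit eigenvector for the largest eigenvalue of
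$\pi(\mu)^*\pi(\mu)$, so that $\pi(\mu_s)f=e^{-s\gamma(\pi)}f$.

For $1\le u<n/B$, define $\nu_u=\mu_s$ with $s=(Bu)^\alpha/\kappa$.  If
$0<|\pi'|\le e^{Bu}$, the hypothesis gives $s\gamma(\pi')\ge Bu$.  Using
\eqref{eq:mixing} and our assumption on $\gamma(\pi)$, we obtain
\begin{equation}\label{eq:walk}
  \Was(\nu_u)\le e^{-u},\qquad
  \pi(\nu_u)f=\theta_uf,\qquad
  \theta_u\ge\exp\bigl(-n(Bu/n)^\alpha\bigr).
\end{equation}
The first two conditions in \eqref{eq:eta} give $u_i<n/B$ and
$\theta_{u_i}^2\ge e^{-\Delta_i/4}$.

Define
\[
  \phi_i(t)=\int_G\langle\pi(g^{-1}tg)f,f\rangle\,d\nu_{u_i}(g).
\]
We shall find $t_0,\dots,t_I\in G\setminus\{1\}$ such that
\begin{equation}\label{eq:goal}
  |\phi_i(t_i)|\ge e^{-\Delta_i},\qquad
  \Bigl|\log\frac1{|t_i|}-R_i\Bigr|\le b\Delta_i .
\end{equation}

\smallskip
\emph{Selecting an element.}
Suppose that $w$ is a random element of $G$ for which $M=\E\,\pi(w)$ is
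positive semidefinite, and that $\mathcal B$ is an event with
\begin{equation}\label{eq:select}
  \langle Mf,f\rangle\ge e^{-\Delta_i/2},\qquad
  \Prob(\mathcal B)\ll e^{-\Delta_i}.
\end{equation}
The quadratic form of $M$ is convex, so
\[
  \E\,\phi_i(w)
  =\int\langle M\pi(g)f,\pi(g)f\rangle\,d\nu_{u_i}(g)
  \ge\theta_{u_i}^2\langle Mf,f\rangle
  \ge e^{-3\Delta_i/4}.
\]
Since $|\phi_i|\le1$ and $n$ is large, some outcome outside $\mathcal B$ has
$|\phi_i(w)|\ge e^{-\Delta_i}$.  Each $t_i$ will be chosen in this way.

\smallskip
\emph{The first element.}
Put $u=2(m+1)R_0$ and $\nu=\nu_u$.  The last condition in \eqref{eq:eta} gives
$u<n/B$ and $\theta_u^2\ge e^{-\Delta_0/2}$.  Partition $G$ into
$O(e^{mR_0})$ Borel cells of diameter at most $e^{-R_0}$.  For a cell $Q$ of
positive measure, let $\nu^Q$ be $\nu$ conditioned on $Q$.  Choose $Q$ with
probability $\nu(Q)$, draw $y,y'$ independently from $\nu^Q$, and let
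$w=y^{-1}y'$.  Then $|w|\le e^{-R_0}$, and
\[
  M=\sum_Q\nu(Q)\,\pi(\nu^Q)^*\pi(\nu^Q),\qquad
  \langle Mf,f\rangle\ge\|\pi(\nu)f\|^2\ge e^{-\Delta_0/2}.
\]

Let $r=e^{-R_0-b\Delta_0}$.  By \eqref{eq:room} and \eqref{eq:walk},
$\Was(\nu)\le r^{m+1}$.  Testing against a cutoff with Lipschitz constant
$1/r$ shows that every ball of radius $r$ has $\nu$-measure $O(r^m)$.  Each
cell therefore contributes $O(r^m)$ to the probability of the event
$\mathcal B=\{|w|\le r\}$, and
\[
  \Prob(\mathcal B)\ll e^{mR_0}r^m\le e^{-\Delta_0}.
\]
Thus \eqref{eq:select} holds for $i=0$, and the selected value $t_0$ satisfies
\eqref{eq:goal}.

\smallskip
\emph{The inductive step.}
Suppose that $t=t_i$ has been found and that $i<I$.  Put
\[
  \rho=\rho(t,\nu_{u_i}),\qquad S=\int\pi(g^{-1}tg)\,d\nu_{u_i}(g).
\]
Then $\|Sf\|\ge|\phi_i(t)|\ge e^{-\Delta_i}$ and $\pi(\rho)=(S^*S)^m$.
Jensen's inequality for the spectral measure of $S^*S$ gives
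$\langle\pi(\rho)f,f\rangle\ge e^{-2m\Delta_i}$.  Let $w$ be the value of
$W_j$ at independent letters with law $\rho$.  By Lemma~\ref{lem:reflection}
and \eqref{eq:Lambda}, the operator $M=\E\,\pi(w)$ is positive semidefinite
and
\[
  \langle Mf,f\rangle\ge e^{-2m\ell\Delta_i}\ge e^{-\Delta_{i+1}/2}.
\]

Put $\delta=e^{-b\Delta_i}$.  By \eqref{eq:room} and \eqref{eq:goal}, we have
$|t|\le\delta$.  Lemma~\ref{lem:size} shows that
$\mathcal B=\{|w|\le\delta|t|^k\}$ satisfies
\[
  \Prob(\mathcal B)\ll e^{-cb\Delta_i}+e^{-3b\Delta_i}\ll e^{-\Delta_{i+1}}.
\]
Hence \eqref{eq:select} holds with index $i+1$.  The selected value $t_{i+1}$
satisfies the first condition in \eqref{eq:goal}, as well as
$\delta|t|^k<|t_{i+1}|\le C|t|^k$.  For large $n$ we have
$\log C\le b\Delta_i$, and so
\[
  \Bigl|\log\frac1{|t_{i+1}|}-R_{i+1}\Bigr|
  \le kb\Delta_i+b\Delta_i\le b\Delta_{i+1}.
\]
This completes the construction of the elements $t_i$.

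\smallskip
\emph{The contradiction.}
Let $t=t_I$ and $\Delta=\Delta_I$.  Since $R_I=n-2b\Delta$, condition
\eqref{eq:goal} gives
\[
  e^{b\Delta}\le|\pi||t|\le e^{3b\Delta}.
\]
For $g,g'\in G$, we have
\[
  \|\pi(g)-\pi(g')\|\le|\pi|\,d(g,g'),\qquad
  d(g^{-1}tg,\,g'^{-1}tg')\ll|t|\,d(g,g').
\]
The function $g\mapsto\langle\pi(g^{-1}tg)f,f\rangle$ therefore has Lipschitz
constant $O(e^{3b\Delta})$.  By Schur's lemma, its Haar integral is
$\chi_\pi(t)/\dim\pi$.  Lemma~\ref{lem:character} and the bound
$\Was(\nu_{u_I})\le e^{-4b\Delta}$ now give
\[
  |\phi_I(t)|\ll e^{-cb\Delta}+e^{-b\Delta}\ll e^{-\Lambda\Delta}.
\]
As $\Lambda>1$ and $\Delta=\eta n$, this contradicts \eqref{eq:goal} for large
$n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Take $r_0$ from Proposition~\ref{prop:induction}.  Enlarge it so that
$r_0\ge e$ and some non-trivial $\pi$ has $|\pi|\le r_0$.  Put
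$\kappa=\gap_{r_0}(\mu)$; we may assume $\kappa>0$.  For $0<|\pi|\le r_0$,
\[
  \gamma(\pi)h(\pi)^A\ge1-\|\pi(\mu)\|\ge\kappa .
\]
Only finitely many irreducible representations lie below any given frequency.
By induction on $|\pi|$, Proposition~\ref{prop:induction} therefore gives
$\gamma(\pi)h(\pi)^A\ge\kappa$ for all non-trivial $\pi$.  If $r\ge r_0$ and
$0<|\pi|\le r$, then
\[
  1-\|\pi(\mu)\|\ge\tfrac12\gamma(\pi)\ge\tfrac12\kappa(\log r)^{-A}.
  \qedhere
\]
\end{proof}

\section{Application to equidistribution and inverse-free compilation}
\label{sec:applications}

Borda \cite{Borda2021} deduced from Varj\'u's theorem that a random walk which
converges to Haar measure does so at the rate $\exp(-cL^{1/3})$ after $L$
steps.  His argument turns a gap exponent $A$ into the exponent $1/(1+A)$,
which is below $1/2$ for all of Varj\'u's values.  The same argument now gives
the following.

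\begin{corollary}[Equidistribution]\label{cor:mixing}
Let $A>A_G$, and suppose that $\mu^{*L}$ converges weakly to Haar measure.
There are $C,c>0$ such that
\[
  \Was(\mu^{*L})\le C\exp\bigl(-cL^{1/(1+A)}\bigr)\qquad(L\ge1).
\]
The exponent of $L$ can be taken larger than $1/2$ for every $G$, and equal to
$0.5588$ for $\SU(2)$ and $\SO(3)$.
\end{corollary}

\begin{proof}
We have $\pi(\mu)^L\to0$ for every non-trivial irreducible $\pi$.  Hence
$\gap_{r_0}(\mu^{*L_0})>0$ for some $L_0$.  Apply Theorem~\ref{thm:global} to
$\mu^{*L_0}$.  For some $c_1>0$ and all $L\ge L_0$, $r\ge r_0$, we get
\[
  \max_{0<|\pi|\le r}\|\pi(\mu^{*L})\|\le\exp\bigl(-c_1L(\log r)^{-A}\bigr).
\]
Take $\log r=(c_1L/m)^{1/(1+A)}$, with $L$ large.  The right-hand side is then
$r^{-m}$, and \eqref{eq:smoothing} gives $\Was(\mu^{*L})\ll1/r$.
\end{proof}

We turn to gate sets which need not be closed under inversion.  Oszmaniec,
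Sawicki and Horodecki \cite{OSH2022} showed that $O(\log^3(1/\varepsilon))$
gates suffice for precision $\varepsilon$.  For $\SU(d)$, Lemma~5 and
Theorem~6 of \cite{Varju2013} give the exponent $2+2/d$.  The first efficient
algorithm is due to Bouland and Giurgic\u{a}-Tiron \cite{BGT2021}.  Bouland,
Shyaka and Zhang \cite{BSZ2026} recently obtained algorithms for a qubit with
exponent $2.988$ in general, and $2.138$ when the Pauli gates are available.
They conjectured that the existence argument of \cite{OSH2022} could be
improved beyond these exponents for a qubit, and left this open
\cite[Section~1.1]{BSZ2026}.  The next corollary confirms their conjecture.

\begin{corollary}[Inverse-free approximation]\label{cor:inverse-free}
Let $A>A_G$, and let $\mathcal A\subset G$ be a finite set which generates a
dense subgroup.  For $0<\varepsilon<1/2$, every $g\in G$ is within distance
$\varepsilon$ of a product of
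\[
  O\bigl((\log(1/\varepsilon))^{1+A}\bigr)
\]
elements of $\mathcal A$, with no inverses used.  The exponent can be taken
below $2$ for every $G$, and equal to $1.7894$ for $\SU(2)$ and $\SO(3)$.
\end{corollary}

\begin{proof}
Let $\mu$ be uniform on $\mathcal A\cup\{1\}$.  If $\|\pi(\mu)\|=1$, strict
convexity of the unit ball gives a nonzero vector fixed by $\mathcal A$, and
hence by $G$.  Thus $\|\pi(\mu)\|<1$ for every non-trivial irreducible $\pi$,
and Corollary~\ref{cor:mixing} applies.  If the support of $\mu^{*L}$ misses
the open ball of radius $\varepsilon$ about $g$, the test function
$\max\{0,\varepsilon-d(\cdot,g)\}$ gives
$\Was(\mu^{*L})\gg\varepsilon^{m+1}$.  This forces
$L\ll(\log(1/\varepsilon))^{1+A}$.
\end{proof}

Corollary~\ref{cor:inverse-free} is an existence statement.  Our proof does not
provide a polynomial-time algorithm for finding the product.

\end{document}
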